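\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\QX}{\hat{\mathcal{Q}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\bd}{bd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Sherali-Adams Relaxations and Approximate Graph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how far apart two $n$-vertex graphs can be when the $k$th Sherali-Adams relaxation of their isomorphism polytope is non-empty. For $\log n\le k\le cn$, the largest possible edit distance is $\Theta(\frac{n^2}{k}\log\frac nk)$. Moreover, the graphs can have almost nothing in common. For every $\epsilon>0$, there are bounded degree graphs that survive $\Omega(n)$ levels of the Sherali-Adams, Lasserre and Weisfeiler-Lehman hierarchies, although no bijection preserves more than an $\epsilon$ fraction of their edges. This was previously known only for $\epsilon$ close to $1$. At level $n^{1-\delta}$ the fraction can be polynomially small.

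We also show that telling graphs that share a $1-\epsilon$ fraction of their edges from graphs that share at most an $\epsilon$ fraction is NP-hard, and that any linear relaxation doing so has size $2^{n^{\Omega(1)}}$. Finally, under the Exponential Time Hypothesis, the quasipolynomial approximation scheme of Arora, Frieze and Kaplan for dense graphs is essentially optimal.
\end{abstract}

\section{Introduction}

A lift-and-project hierarchy, such as that of Sherali and Adams \cite{SA} or of Lasserre \cite{Las}, approaches an integer program through a sequence of relaxations of growing size. Two questions are asked of it. The first is how many levels it needs to become exact. The second is how good an approximation the earlier levels give, since these are the only ones that can be solved in reasonable time.

For graph isomorphism, the first question is settled. Tinhofer \cite{Tin} showed that the basic linear relaxation has the same power as vertex classification. Malkin \cite{Mal} and Atserias and Maneva \cite{AM} matched the higher Sherali-Adams levels with the Weisfeiler-Lehman (W-L) algorithm; see also \cite{GO}. The graphs of Cai, F\"urer and Immerman \cite{CFI} then show that $\Omega(n)$ levels are needed. The same is true of the Lasserre hierarchy \cite{CSS,OWWZ}.

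The two graphs of a Cai-F\"urer-Immerman pair differ in only a few edges, so they leave the second question open. A relaxation that accepts them is still nearly right. O'Donnell, Wright, Wu and Zhou \cite{OWWZ} took the next step. They constructed sparse graphs that survive $\Omega(n)$ Lasserre levels although every bijection loses some small constant fraction of the edges. This is consistent with the hierarchies being excellent approximation algorithms.

In this paper, we answer the second question. We find the worst-case error of the Sherali-Adams hierarchy, up to a constant factor, at all levels up to $cn$. We show that on graphs with somewhat fewer edges than this error, the hierarchy can be wrong about almost every edge. We then prove corresponding limitations for arbitrary linear relaxations and arbitrary algorithms.

\subsection{Background}

Graphs are simple and undirected, logarithms are to base $2$, and $[N]=\{1,\dots,N\}$. We write $E_G$ for the edge set of $G$, $A_G$ for its adjacency matrix and $\delta_G(u)$ for the set of neighbors of $u$.

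Let $G$ and $H$ have the same vertex set $V$ of size $n$, and let $\psi:V\to V$ be a bijection. We say that $\psi$ \emph{preserves} an edge $e\in E_G$ if $\psi(e)\in E_H$. It \emph{mismatches} a pair $e$ of vertices if exactly one of $e\in E_G$ and $\psi(e)\in E_H$ holds. The \emph{edit distance} $\dist(G,H)$ is the least number of pairs mismatched by a bijection. If $|E_G|=|E_H|>0$, then $\val(G,H)$ is the largest fraction of $E_G$ preserved by a bijection, so that
\[
\dist(G,H)=2\,(1-\val(G,H))\,|E_G|.
\]
We use $\val$ only for graphs with equally many edges.

We follow the formulation of \cite{Mal}. The $k$th Sherali-Adams relaxation $\QX^k_{G,H}$ has a variable $Y_I\ge0$ for each $I\subseteq V^2$ with $|I|\le k$, and the constraints
\begin{align}
\sum_{w\in V}Y_{I\cup\{(u,w)\}}=\sum_{w\in V}Y_{I\cup\{(w,u)\}}&=Y_I &&\forall\, |I|\le k-1,\ u\in V,\label{eq:marg}\\
Y_I&=0 &&\text{if $I$ is not a partial isomorphism from $G$ to $H$},\label{eq:iso}\\
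Y_\emptyset&=1.\label{eq:one}
\end{align}
We write $G\equiv_k H$ if $\QX^k_{G,H}\neq\emptyset$. This relation also controls the other standard hierarchies.
\begin{itemize}
\item For $k>1$, we have $G\equiv_{k+1}H$ if and only if the $k$-dim W-L algorithm does not distinguish $G$ from $H$ \cite{Mal}.
\item Let $\T^k_{G,H}$ be the $k$th Sherali-Adams relaxation of Tinhofer's polytope of doubly stochastic matrices $X$ with $A_GX=XA_H$. Then $G\equiv_{k+1}H$ implies $\T^k_{G,H}\ne\emptyset$, which implies $G\equiv_kH$ \cite{Mal}.
\item If $G\equiv_{3k}H$, then the $k$th Lasserre relaxation is feasible, which in turn implies $G\equiv_kH$. This is due to Roberson and Seppelt \cite{RS}, sharpening \cite{AF}.
\end{itemize}

On the algorithmic side, Arora, Frieze and Kaplan \cite{AFK} approximate $\dist(G,H)$ within $\epsilon n^2$ in time $n^{O(\epsilon^{-2}\log n)}$. Dahan, Grohe, Neuen and Novotn\'y \cite{DGNN} study this additive problem in connection with VC dimension and the W-L algorithm. NP-hardness results for several optimization versions of isomorphism appear in \cite{AKKV}. For nearly isomorphic graphs, O'Donnell et al.\ \cite{OWWZ} prove hardness with a gap of $1-\epsilon$ versus $1-\epsilon_0$, for a small constant $\epsilon_0$, under Feige's random 3XOR hypothesis. Makarychev, Manokaran and Sviridenko \cite{MMS} obtain a gap of $1-\epsilon$ versus $\epsilon$ by a reduction from unique games.

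\subsection{Our Contribution}

Our first theorem gives the rate at which the hierarchy converges.

\begin{theorem}\label{thm:rate}
There is a constant $c>0$ such that, for all positive integers $n,k$ with $\log n\le k\le cn$, the maximum of $\dist(G,H)$ over all $n$-vertex graphs with $G\equiv_kH$ is
\[
\Theta\left(\frac{n^2}{k}\log\frac nk\right).
\]
The implied constants are absolute.
\end{theorem}

For $k<\log n$ the maximum is $\Theta(n^2)$, by monotonicity. So no constant level guarantees an error of $o(n^2)$. For small fixed $\epsilon$ and large $n$, the level needed to guarantee an error of at most $\epsilon n^2$ is $\Theta(\epsilon^{-1}\log n)$.

The upper bound in Theorem \ref{thm:rate} is the easier half, and logarithmic upper bounds for the dense problem are not new \cite{AFK,DGNN}. The lower bound is the case $\epsilon=1/2$ of our main result.

\begin{theorem}\label{thm:gap}
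There is a constant $C$ with the following property. Let $0<\epsilon\le1/2$, and let $n,k$ be positive integers with $\log n\le k\le\epsilon^Cn$. Then there are $n$-vertex graphs $G$ and $H$ such that
\[
G\equiv_kH\qquad\text{and}\qquad\val(G,H)\le\epsilon.
\]
They have at least $\epsilon^C\frac{n^2}{k}\log\frac nk$ edges each, and maximum degree at most $\frac nk\log\frac nk$.
\end{theorem}

Here $\epsilon$ may depend on $n$. Taking first $k=\lfloor\epsilon^Cn\rfloor$, and then $k=3\lceil n^{1-\delta}\rceil$ with $\epsilon=n^{-\delta/(2C)}$, we obtain the following integrality gaps.

\begin{corollary}\label{cor:gap}
The following hold for the Sherali-Adams, Lasserre and W-L hierarchies and all large $n$.
\begin{enumerate}
\item For fixed $\epsilon>0$, there are $n$-vertex graphs of bounded degree with $\val(G,H)\le\epsilon$ that are not distinguished by $\Omega(n)$ levels.
\item For fixed $0<\delta<1$, there are $n$-vertex graphs with $\val(G,H)\le n^{-\Omega(\delta)}$ that are not distinguished by $n^{1-\delta}$ levels.
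\end{enumerate}
\end{corollary}

One may ask whether some other relaxation does better. By a \emph{linear relaxation of order $n$} we mean any polyhedron $\K\subseteq\R^{V^2\times V^2}$ that contains the point $(X_{uv}X_{u'v'})$ for every $n\times n$ permutation matrix $X$. No symmetry is assumed. Its \emph{size} is the least number of inequalities in an extended formulation. It provides the upper bound
\[
\val_\K(G,H)=\sup_{Y\in\K}\ \frac1{2|E_G|}\sum_{u,u',v,v'}(A_G)_{uu'}(A_H)_{vv'}\,Y_{(u,v),(u',v')}\ \ge\ \val(G,H).
\]

\begin{theorem}\label{thm:hard}
Fix $0<\epsilon<1/2$.
\begin{enumerate}
\item It is NP-hard to distinguish $\val(G,H)\ge1-\epsilon$ from $\val(G,H)\le\epsilon$, even for graphs whose degrees are bounded in terms of $\epsilon$.
\item There is $c>0$ such that, for all large $n$ and every linear relaxation $\K$ of order $n$ and size at most $2^{n^c}$, there are graphs with $\val_\K(G,H)\ge1-\epsilon$ and $\val(G,H)\le\epsilon$.
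\end{enumerate}
\end{theorem}

The reduction is deterministic and does not pass through unique games. Exact isomorphism of bounded degree graphs is decidable in polynomial time \cite{Luks}, so part (1) does for Luks's algorithm what H\aa stad's theorem \cite{Has} does for Gaussian elimination: a small amount of noise destroys every nontrivial guarantee.

Our last result shows that the running time of \cite{AFK} cannot be made polynomial under a standard assumption.

\begin{theorem}\label{thm:dense}
Assume the Exponential Time Hypothesis. There is $\epsilon>0$ such that, for every $\delta>0$, no algorithm approximates $\dist(G,H)$ within $\epsilon n^2$ in time $n^{(\log n)^{1-\delta}}$.
\end{theorem}

Like \cite{CFI,OWWZ}, all our constructions compare the graph of a linear system with the graph of its homogeneous version. Related constructions for inapproximability in counting logic, including ones with vector-valued unknowns, appear in \cite{AD,TF}. Two further ideas give Theorem \ref{thm:gap}. Each unknown is a vector of dimension proportional to the number of scalar equations in which it occurs, which yields the factor $\log(n/k)$. And we analyze an arbitrary bijection by sampling one vertex independently for each unknown, which works even when the bijection preserves very few edges.

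The upper bound is proved in Section \ref{sec:comb}. Section \ref{sec:SA} proves Theorem \ref{thm:gap} and completes Theorem \ref{thm:rate}. Theorems \ref{thm:hard} and \ref{thm:dense} are proved in Section \ref{sec:comp}. Two lemmas on random graphs are left to the appendix.

\section{Combinatorial Algorithms}\label{sec:comb}

In this section, we turn a point of $\QX^k_{G,H}$ into a bijection with few mismatches.

\subsection{Vertex Classification}

A partition of $V$ is \emph{equitable} if any two vertices of the same cell have equally many neighbors in each cell. For $S\subseteq V$, let $\pi_S$ be the coarsest equitable partition in which each vertex of $S$ is a cell by itself. It is computed by the classic vertex classification algorithm.

\begin{definition}
The \emph{irregularity} of a vertex $x$ with respect to a partition $\pi$ is
\[
\iota_\pi(x)=\sum_{Z\in\pi}\min\big(|Z\cap\delta_G(x)|,\ |Z\setminus\delta_G(x)|\big).
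\]
\end{definition}
Refining $\pi$ cannot increase $\iota_\pi(x)$. The next lemma uses the smaller-half argument familiar from partition refinement.

\begin{lemma}\label{lem:greedy}
For every graph $G$ and integer $d\ge1$, there is a set $S$ with $|S|\le\frac nd(\log d+2)$ such that $\iota_{\pi_S}(x)<d$ for all $x\in V$.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$. While some vertex $x$ has $\iota_{\pi_S}(x)\ge d$, add it to $S$. Such a step cuts each cell $Z$ into the parts $Z\cap\delta_G(x)$ and $Z\setminus\delta_G(x)$, and may refine these further. Call the smaller part \emph{light}, breaking ties arbitrarily. The light parts of a step have total size at least $d$.

First consider the steps in which some light part has size at least $d$. All cells and parts that ever occur form a laminar family. Its members of size at least $d$ form a tree under inclusion, with at most $n/d$ leaves. Each step under consideration gives a different branching node of this tree. So there are at most $n/d$ such steps.

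In every other step, at least $d$ vertices lie in light parts of size less than $d$. The successive light parts containing a given vertex at least halve in size, so at most $\log d+1$ of them have size less than $d$. Hence there are at most $\frac nd(\log d+1)$ other steps.
\end{proof}

\subsection{Rounding}

We now condition on the image of $S$ and apply Tinhofer's correspondence \cite{Tin}, whose short proof we include.

\begin{lemma}\label{lem:round}
Let $d\ge1$ be an integer, and suppose that $G\equiv_kH$ with $k\ge\frac nd(\log d+2)+2$. Then there is a bijection under which every vertex lies in fewer than $2d$ mismatched pairs. In particular, $\dist(G,H)<dn$.
\end{lemma}
\begin{proof}
Take $S$ from Lemma \ref{lem:greedy} and $Y\in\QX^k_{G,H}$. By (\ref{eq:marg}) and (\ref{eq:one}), there is a set $I=\{(s,s'):s\in S\}$ with $Y_I>0$. Let $X_{uv}=Y_{I\cup\{(u,v)\}}/Y_I$. Then $X$ is doubly stochastic, and $X_{ss'}=1$ for $s\in S$. By (\ref{eq:marg}) and (\ref{eq:iso}),
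\[
(A_GX)_{uv}=\frac1{Y_I}\sum_{u'\in\delta_G(u)}\ \sum_{v'\in\delta_H(v)}Y_{I\cup\{(u',v),(u,v')\}}=(XA_H)_{uv}.
\]

Consider the bipartite graph whose edges are the positive entries of $X$. Let $(Z_i,Z_i')$ be the two sides of its $i$th component. Then $|Z_i|=|Z'_i|$, and the indicator vectors satisfy $X1_{Z_i'}=1_{Z_i}$ and $X^T1_{Z_i}=1_{Z_i'}$. Hence $f=A_G1_{Z_i}$ and $g=A_H1_{Z_i'}$ satisfy $Xg=f$ and $X^Tf=g$, so
\[
\sum_{u,v}X_{uv}(f_u-g_v)^2=\|f\|^2+\|g\|^2-2f^TXg=0.
\]
Therefore $|\delta_G(u)\cap Z_i|=|\delta_H(v)\cap Z_i'|$ for all $i,j$ and all $u\in Z_j$, $v\in Z_j'$. In particular, the partition $\{Z_i\}$ is equitable, and so it refines $\pi_S$.

Let $\psi$ be any bijection with $\psi(Z_i)=Z'_i$ for all $i$, and let $x\in V$. The sets $\delta_G(x)$ and $\psi^{-1}(\delta_H(\psi(x)))$ meet $Z_i$ in the same number $m_i$ of vertices. They therefore differ in at most $\sum_i2\min(m_i,|Z_i|-m_i)\le2\iota_{\pi_S}(x)<2d$ vertices.
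\end{proof}

\section{Sherali-Adams Relaxations}\label{sec:SA}

In this section, we construct the graphs of Theorem \ref{thm:gap}. Fix a power of two $q\ge256$ and integers
\[
k\ge r\ge8,\qquad N\ge q^{13}k,\qquad D=q^5r.
\]
Let $W=\F_q^{7r}$. Note that $\F_q$ has characteristic $2$.

\subsection{The Graphs}

We begin with a graph that is locally sparse and far from having any symmetry. The last property below is a variant of the robust asymmetry of random graphs used in \cite{OWWZ}. The proof is in the appendix.

\begin{lemma}\label{lem:base}
There is a graph $F$ on $[N]$ with the following properties.
\begin{enumerate}
\item[(F1)] It has maximum degree at most $2D$, and $|E_F|\ge ND/4$.
\item[(F2)] Every set of $s\le4k$ vertices spans at most $rs/4$ edges.
\item[(F3)] If a partial map $f$ from $[N]$ to $[N]$ takes each value at most four times, then at most $ND/q^2$ edges $e\in E_F$ within its domain satisfy $f(e)\in E_F\setminus\{e\}$.
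\end{enumerate}
\end{lemma}

Next, we put one linear equation on each edge of $F$.

\begin{lemma}\label{lem:eqs}
There are linear forms $\phi_e:W\to\F_q$ and scalars $b_e\in\F_q$, for $e\in E_F$, with the following properties.
\begin{enumerate}
\item[(E1)] The forms on any $r$ or fewer edges with a common end are linearly independent.
\item[(E2)] For $x\in W^N$, let $E_x$ be the set of edges $e=\{u,v\}$ with $\phi_e(x_u+x_v)=0$. For all $x,x'\in W^N$, at most $|E_x|/q+|E_F|/q^2$ edges $e=\{u,v\}\in E_x$ satisfy $\phi_e(x'_u+x'_v)=b_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $4D$ forms one at a time, each avoiding the linear combinations of fewer than $r$ earlier forms. This is possible because the number of forms to avoid is at most
\[
\binom{4D}{r}q^r\le(4\mathrm{e}q^6)^r<q^{7r}.
\]
By (F1), the edges of $F$ can be properly colored with these $4D$ forms. This gives (E1).

Choose the $b_e$ independently and uniformly. For fixed $x,x'$, the number of edges counted in (E2) is binomial with mean $|E_x|/q$. By Hoeffding's inequality, it exceeds its mean by $|E_F|/q^2$ with probability at most $\exp(-2|E_F|/q^4)\le\exp(-qrN/2)$. There are $\exp(14rN\ln q)$ pairs $x,x'$, and $14\ln q<q/2$. So some choice satisfies (E2).
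\end{proof}

\begin{definition}
The graphs $G$ and $H$ have vertex set $[N]\times W$. We call $\{u\}\times W$ the \emph{fiber} over $u$. For each edge $e=\{u,v\}$ of $F$, the vertices $(u,x)$ and $(v,y)$ are adjacent
\[
\text{in $G$ if }\phi_e(x+y)=0,\qquad\text{and in $H$ if }\phi_e(x+y)=b_e.
\]
There are no other edges.
\end{definition}
Each $\phi_e$ is non-zero by (E1). So both graphs have $|E_F||W|^2/q$ edges and maximum degree at most $2D|W|/q$.

\subsection{A Feasible Point}

A solution $a\in W^N$ of the equations $\phi_e(a_u+a_v)=b_e$ would give the isomorphism $(u,x)\mapsto(u,x+a_u)$. We use local solutions in its place, following the boundary expansion method of \cite{BW,Gri,Sch}.

\begin{lemma}\label{lem:feasible}
We have $G\equiv_kH$.
\end{lemma}
\begin{proof}
For $c\in\F_q^{E_F}$, let $V(c)$ be the set of ends of edges in the support of $c$, and put
\[
\partial_uc=\sum_{e\ni u}c_e\phi_e,\qquad\bd(c)=\{u\in[N]:\partial_uc\ne0\}.
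\]
By (E1), every vertex of $V(c)\setminus\bd(c)$ lies on more than $r$ edges of the support. If $|V(c)|\le4k$, then by (F2) the degrees in the support sum to at most $r|V(c)|/2$. Hence
\begin{equation}\label{eq:bd}
|V(c)|\le4k\quad\Longrightarrow\quad|V(c)|\le2|\bd(c)|.
\end{equation}

For $U\subseteq[N]$ with $|U|\le k$, let $\CC(U)$ be the set of all $c$ with $|V(c)|\le4k$ and $\bd(c)\subseteq U$. By (\ref{eq:bd}), each such $c$ in fact has $|V(c)|\le2k$. So $\CC(U)$ is closed under addition and is a linear space. Let $\A(U)$ be the set of solutions $a\in W^U$ of
\begin{equation}\label{eq:local}
\sum_{u\in U}(\partial_uc)(a_u)=\sum_ec_eb_e\qquad\forall c\in\CC(U).
\end{equation}
This system is closed under linear combinations. If the left side of one of its equations vanishes identically, then $c=0$ by (\ref{eq:bd}), so the right side vanishes too. Thus $\A(U)$ is a non-empty affine space.

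Let $U\subseteq U'$ with $|U'|\le k$. The projection of $\A(U')$ to $W^U$ is defined by those equations for $U'$ that involve no unknown outside $U$. These are exactly the equations for $U$. So $\A(U')$ projects onto $\A(U)$, and the uniform distribution projects to the uniform distribution.

Given a set $I$ of at most $k$ pairs of vertices, choose $U$ of size at most $k$ such that the first entry of each pair lies in a fiber over $U$. For $a$ uniform in $\A(U)$, define
\[
Y_I=\Pr\big[\text{every pair in $I$ has the form }((u,x),(u,x+a_u))\big].
\]
By the previous paragraph, this does not depend on the choice of $U$. Clearly $Y\ge0$ and (\ref{eq:one}) holds. To check (\ref{eq:marg}) for a vertex in the fiber over $u$, choose $U$ to contain $u$, and note that translation by $a_u$ permutes this fiber.

Finally, suppose that $e=\{u,v\}\subseteq U$ is an edge of $F$. The unit vector of $e$ lies in $\CC(U)$, so $\phi_e(a_u+a_v)=b_e$ for all $a\in\A(U)$. Translation by $a$ is therefore an isomorphism between the subgraphs of $G$ and $H$ induced on $U\times W$. This gives (\ref{eq:iso}).
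\end{proof}

\subsection{Comparison of the Two Graphs}

A bijection need not act by translations, and it may scatter a fiber over the whole graph. There are too many bijections for a union bound. However, the restriction of a bijection to one vertex from each fiber is an object of the kind covered by (F3) and (E2).

\begin{lemma}\label{lem:far}
We have $\val(G,H)\le14/q$.
\end{lemma}
\begin{proof}
Let $\psi$ be a bijection that preserves $m$ edges. Choose $x_u\in W$ independently and uniformly for $u\in[N]$, and write
\[
\psi(u,x_u)=(f(u),x'_u).
\]
Since $\psi$ is a bijection and all fibers have the same size,
\begin{equation}\label{eq:load}
\sum_{w\in[N]}\Pr[f(w)=u']=1\qquad\forall u'\in[N].
\end{equation}
Call $u$ \emph{crowded} if $f$ takes the value $f(u)$ more than four times. Let $Z$ be the number of edges $\{u,v\}\in E_F$ such that $\{(u,x_u),(v,x_v)\}$ is a preserved edge of $G$ and neither $u$ nor $v$ is crowded.

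First, we bound $\E Z$ from below. Fix a preserved edge, joining the fibers over $u$ and $v$. Both its ends are chosen with probability $|W|^{-2}$. Condition on this event. Then $f(u)$ and $f(v)$ are fixed, and they are distinct because no fiber contains an edge of $H$. The other choices remain uniform. By (\ref{eq:load}) and Markov's inequality, each of $u$ and $v$ is crowded with probability at most $1/4$. Hence
\[
\E Z\ge\frac{m}{2|W|^2}.
\]

Next, we bound $\E Z$ from above. Every edge $e=\{u,v\}$ counted by $Z$ has $f(e)\in E_F$, and it is of one of three kinds.
\begin{enumerate}
\item We have $f(e)\ne e$. Apply (F3) to the restriction of $f$ to the vertices that are not crowded. There are at most $ND/q^2\le4|E_F|/q^2$ such edges.
\item The map $f$ exchanges $u$ and $v$. There are at most $N/2\le|E_F|/q^2$ such edges.
\item The map $f$ fixes $u$ and $v$. Then $e\in E_x$ and $\phi_e(x'_u+x'_v)=b_e$. Since $\E|E_x|=|E_F|/q$, property (E2) bounds the expected number of such edges by $2|E_F|/q^2$.
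\end{enumerate}
Thus $\E Z\le7|E_F|/q^2$, and so $m\le14|E_F||W|^2/q^2=(14/q)|E_G|$.
\end{proof}

It remains to choose the parameters. Adding equally many isolated vertices to both graphs does not change $\val$, because every partial injection extends to a bijection. It also preserves $G\equiv_kH$: in the proof of Lemma \ref{lem:feasible}, let each translation fix the new vertices.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $q$ be the least power of two with $q\ge\max(256,14/\epsilon)$. Then $q\le\epsilon^{-8}$. Take $C=552$, so that $n\ge q^{69}k$. Let $r$ be the largest integer with $q^{13+7r}k\le n$, and let $N=\lfloor n/q^{7r}\rfloor$. Then
\[
8\le r\le\log\frac nk\le k,\qquad q^{13}k\le N<q^{20}k,\qquad\frac n2\le N|W|\le n.
\]
Also, $n/k<q^{20+7r}\le q^{10r}$, which gives $r\ge q^{-1}\log(n/k)$.

Construct $G$ and $H$ as above, and add isolated vertices until they have $n$ vertices. Lemmas \ref{lem:feasible} and \ref{lem:far} give $G\equiv_kH$ and $\val(G,H)\le\epsilon$. The number of edges is at least
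\[
\frac{ND|W|^2}{4q}\ge\frac{q^4r\,n^2}{16N}\ge q^{-18}\,\frac{n^2}k\log\frac nk\ge\epsilon^C\,\frac{n^2}k\log\frac nk.
\]
The maximum degree is at most $2q^4rn/N\le rn/k\le\frac nk\log\frac nk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Take $c=2^{-C}$. Theorem \ref{thm:gap} with $\epsilon=1/2$ gives graphs with $\dist(G,H)\ge|E_G|$, which proves the lower bound. For the upper bound, let $d=\lceil C'\frac nk\log\frac nk\rceil$. If $C'$ is a large enough absolute constant, then $\frac nd(\log d+2)\le k/2\le k-2$, and Lemma \ref{lem:round} applies.
\end{proof}

\section{Comparison with Other Approaches}\label{sec:comp}

In this section, we turn from hierarchies to arbitrary algorithms and relaxations. Both parts of Theorem \ref{thm:hard} come from one reduction, which we describe first.

\subsection{A Reduction from Linear Equations}

A \emph{system} $\Phi$ is a list of $M$ equations $x_{i_1}+x_{i_2}+x_{i_3}=b$ over $\F_2$ in $N$ unknowns, with three distinct unknowns in each equation. We write $\opt(\Phi)$ for the largest fraction of them that can be satisfied.

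Choose a prime $p$ with $6M\le p\le12M$, and let $P$ be the projective line over $\F_p$. Write each equation with its unknowns in all six orders, and assign these $6M$ ordered equations to the points of $P$ as evenly as possible. Each then occupies between half and twice its proportional share of $P$. The equation at $e\in P$ is written
\[
x_{i_1(e)}+x_{i_2(e)}+x_{i_3(e)}=b_e.
\]

We need an explicit substitute for (F3). As in the work of Goldreich and Wigderson \cite{GW}, we use permutations that expand on pairs. Let $\sigma_4$ be the identity on $P$, let $\sigma_5(e)=e+1$, and let $\sigma_6(e)=e/(e+1)$. By Selberg's theorem, the Cayley graphs of $SL_2(\F_p)$ for the two elementary matrices that induce $\sigma_5$ and $\sigma_6$ form an expander family \cite[Section 4.4]{Lub}. This group is transitive on ordered pairs of distinct points of $P$, and expansion passes to quotients. So there is an absolute constant $h>0$ such that
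\begin{equation}\label{eq:selberg}
|\sigma_5Z\setminus Z|+|\sigma_6Z\setminus Z|\ge h|Z|
\end{equation}
for every set $Z$ consisting of at most half of these pairs.

\begin{definition}
The bipartite graph $\Lambda(b)$ has the following vertices.
\begin{itemize}
\item The left vertices are $(s,e,a)$, with $s\in\{1,2\}$, $e\in P$ and $a=(a_1,a_2)\in\F_2^2$.
\item The right vertices are $(j,i,z)$, with $j\in\{1,2,3\}$, $i\in[N]$ and $z\in\F_2$, and $(j,e)$, with $j\in\{4,5,6\}$ and $e\in P$.
\end{itemize}
Put $a_3=a_1+a_2+b_e$. For $j\le3$, the vertex $(s,e,a)$ is adjacent to $(j,i_j(e),a_j)$. For $j\ge4$, it is adjacent to $(j,e)$ if $s=1$, and to $(j,\sigma_je)$ if $s=2$. The \emph{color} of a vertex consists of its side and its first coordinate.
\end{definition}

Let $\Lambda(0)$ be defined in the same way with all $b_e$ replaced by $0$. For $a\in\F_2^2$, let $\Lambda_a$ be the subgraph of $\Lambda(0)$ formed by the edges at left vertices with last coordinate $a$. These four subgraphs partition the edges of $\Lambda(0)$, and they are isomorphic as colored graphs.

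\begin{lemma}\label{lem:game}
There is an absolute constant $\gamma>0$ with the following property. If $\opt(\Phi)\le5/9$, then every color-preserving map from $\Lambda_0$ to $\Lambda(b)$, injective or not, sends at least a $\gamma$ fraction of the edges to non-edges.
\end{lemma}
\begin{proof}
First, we show that it does not help to use different assignments in the three positions. Let $T(x,y,z)$ be the average of $(-1)^bx_{i_1}y_{i_2}z_{i_3}$ over the $6M$ ordered equations. This is a symmetric trilinear form on $\R^N$. The polynomial $T(w,w,w)$ is multilinear and odd, and it is at most $1/9$ on $\{\pm1\}^N$. So $|T(w,w,w)|\le1/9$ on $[-1,1]^N$. For $x,y,z\in\{\pm1\}^N$, take independent random signs $\xi_1,\xi_2,\xi_3$ and put $w=(\xi_1x+\xi_2y+\xi_3z)/3$. Then
\[
T(x,y,z)=\tfrac{27}{6}\,\E\big[\xi_1\xi_2\xi_3\,T(w,w,w)\big]\le\tfrac12.
\]
So any three assignments, one for each position, violate at least a quarter of the ordered equations. They therefore violate the equations at $|P|/8$ or more points.

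Now let $f$ be a color-preserving map that sends $m$ of the $12|P|$ edges of $\Lambda_0$ to non-edges. Let $f_s(e)$ be the second coordinate of $f(s,e,0)$. For $j\ge4$, if both edges at $(j,\sigma_je)$ are sent to edges, then $f_1(\sigma_je)=\sigma_jf_2(e)$. This equality thus fails for at most $m$ pairs $(j,e)$. For $j=4$ it says $f_1(e)=f_2(e)$. Hence
\[
f_1(\sigma_je)=\sigma_jf_1(e)
\]
for all but $2m$ pairs $(j,e)$ with $j\in\{5,6\}$.

Let $Z=\{(e,f_1(e)):f_1(e)\ne e\}$, which has at most $p+1$ elements. If $(e,f_1(e))\in Z$ and the last equality holds, then $\sigma_j$ maps this pair into $Z$. So (\ref{eq:selberg}) gives $|Z|\le2m/h$.

For $j\le3$, let the $j$th assignment give to $x_i$ the last coordinate of $f(j,i,0)$. If $f_1(e)=e$ and all edges at $(1,e,0)$ are sent to edges, then these three assignments satisfy the equation at $e$. Therefore $|P|/8\le m+2m/h$, which proves the lemma.
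\end{proof}

Next, we amplify the gap. For a colored bipartite graph $\Lambda$, let $\Lambda^t$ have the $t$-tuples of left vertices on the left and the $t$-tuples of right vertices on the right. Two tuples are adjacent if they are adjacent in every coordinate. The color of a tuple is the tuple of its colors.

Consider the following two-prover game. The provers receive the two ends of a random edge of $\Lambda_0$. Each answers with a vertex of $\Lambda(b)$ of the same color as its question, and they win if their answers are adjacent. This is a projection game, since each left vertex has exactly one neighbor of each right color. Strategies for its $t$-fold repetition are the color-preserving maps from $\Lambda_0^t$ to $\Lambda(b)^t$.

Rao \cite{Rao} proved that if a projection game has value at most $1-\gamma$, then its $t$-fold repetition has value at most $\exp(-\Omega(\gamma^2t))$, whatever the number of possible answers. We fix $t=t(\epsilon)$ so that this bound is at most $\epsilon/2$. The edges of $\Lambda(0)^t$ are partitioned into $4^t$ colored copies of $\Lambda_0^t$. So, when $\opt(\Phi)\le5/9$,
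\begin{equation}\label{eq:rep}
\text{every color-preserving map $\Lambda(0)^t\to\Lambda(b)^t$ sends at most an $\epsilon/2$ fraction of edges to edges.}
\end{equation}

Finally, we replace the colors by degrees of different orders of magnitude.

\begin{definition}
Number the colors of the two powers $1,\dots,L$. Let $\Delta$ be an upper bound on their degrees, and let $K=\lceil4L^2\Delta/\epsilon\rceil$. Replace each vertex $v$ of color $c$ by the \emph{cloud} $\{v\}\times[K]^{L+c}$. For each edge $\{v,v'\}$ with $v$ on the left, and each word $w\in[K]^{2L}$, join the vertex of the cloud of $v$ given by a prefix of $w$ to the vertex of the cloud of $v'$ given by a suffix of $w$. Let $G_\Phi$ and $H_\Phi$ be the uncolored graphs obtained in this way from $\Lambda(0)^t$ and $\Lambda(b)^t$.
\end{definition}

The prefix and suffix together determine $w$. So if each power has $m$ edges, then $G_\Phi$ and $H_\Phi$ have $mK^{2L}$ edges. The left end of an edge of $G_\Phi$ specifies $t$ points of $P$, and we call their equations \emph{the equations of the edge}. For a uniformly random edge, each of these points is uniform in $P$.

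\begin{lemma}\label{lem:red}
The graphs $G_\Phi$ and $H_\Phi$ have the following properties.
\begin{enumerate}
\item For every $x\in\F_2^N$, there is a bijection $\psi_x$ that preserves each edge all of whose equations are satisfied by $x$.
\item If $\opt(\Phi)\le5/9$, then $\val(G_\Phi,H_\Phi)\le\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider the color-preserving bijection
\[
(s,e,a)\mapsto\big(s,e,a+(x_{i_1(e)},x_{i_2(e)})\big),\qquad(j,i,z)\mapsto(j,i,z+x_i),\qquad(j,e)\mapsto(j,e).
\]
If $x$ satisfies the equation at $e$, then it sends all edges of $\Lambda(0)$ at $(s,e,a)$ to edges of $\Lambda(b)$. Let $\psi_x$ apply it in each of the $t$ coordinates, leaving the position within a cloud unchanged.

(2) Let $\psi$ be a bijection, and give each vertex the color of its cloud. A vertex of color $c$ has degree at most $\Delta K^{L-c}$. In either graph, at most $2mK^{L+c}$ vertices of color $c$ are not isolated.

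Fix colors $c\ne c'$, and consider the vertices of color $c$ that are mapped to color $c'$ and lie on a preserved edge. There are at most $2mK^{L+\min(c,c')}$ of them. Each lies on at most $\Delta K^{L-\max(c,c')}$ preserved edges. Summing over $c\ne c'$, the number of preserved edges with an end that changes color is at most
\[
2L^2\Delta mK^{2L-1}\le\tfrac\epsilon2\,mK^{2L}.
\]

For each word $w$, the edges of $G_\Phi$ defined by $w$ form a copy of $\Lambda(0)^t$. Send each vertex of this copy to the vertex of $\Lambda(b)^t$ whose cloud contains its image under $\psi$. Where this changes the color, use an arbitrary vertex of the correct color instead. By (\ref{eq:rep}), the copy contains at most $\epsilon m/2$ preserved edges whose ends keep their colors. Summing over the $K^{2L}$ words completes the proof.
\end{proof}

\subsection{Polynomial Time Algorithms}

H\aa stad \cite{Has} proved that, for every $\eta>0$, it is NP-hard to distinguish $\opt(\Phi)\ge1-\eta$ from $\opt(\Phi)\le1/2+\eta$. His reduction starts from formulas with bounded occurrence, and in the resulting systems each unknown occurs a number of times bounded in terms of $\eta$.

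\begin{proof}[Proof of Theorem \ref{thm:hard}(1)]
Take $\eta=\min(1/18,\epsilon/(2t))$. For these systems we may take $\Delta$, and hence $K$, to be a constant. So $G_\Phi$ and $H_\Phi$ have bounded degree and can be constructed in polynomial time. If $x$ violates at most an $\eta$ fraction of $\Phi$, then it violates the equations at no more than $2\eta|P|$ points. Then $\psi_x$ preserves a fraction at least $1-2t\eta\ge1-\epsilon$ of the edges. The other case is Lemma \ref{lem:red}(2).
\end{proof}

\subsection{General Polyhedral Relaxations}

A linear relaxation for systems in $N$ unknowns is a polyhedron, independent of the system, with a designated point for each assignment. Each system has a linear objective whose value at these points is the fraction of equations satisfied. Kothari, Meka and Raghavendra \cite{KMR} proved the following. For each $\eta>0$ there is $c_0>0$ such that, for large $N$, every such relaxation of size at most $2^{N^{c_0}}$ has optimum at least $(2-\eta)\opt(\Phi)$ for some system $\Phi$.

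\begin{proof}[Proof of Theorem \ref{thm:hard}(2)]
Take $\eta$ as above. We apply the reduction to systems with exactly $M=N^4$ equations, using the same $p$ and the same bound $\Delta=(8|P|)^t$ for all of them. Rename each left vertex $(s,e,a)$ as $(s,e,i_1(e),i_2(e),a)$, and add all other tuples $(s,e,i,i',a)$ as isolated vertices. Let $\psi_x$ add $(x_i,x_{i'})$ to the last coordinate of such a tuple.

Now neither the vertex set of $G_\Phi$ and $H_\Phi$ nor the bijection $\psi_x$ depends on $\Phi$. The image of each vertex under $\psi_x$ depends on at most $2t$ coordinates of $x$. There are at most $N^{c_1}$ vertices, with $c_1=c_1(\epsilon)$. Given $n$, take $N=\lfloor n^{1/c_1}\rfloor$ and add isolated vertices, fixed by every $\psi_x$, to reach $n$.

Let $\mu$ range over consistent families of probability distributions on assignments to sets of at most $4t$ unknowns. These form a polytope of size $N^{O(t)}$. The formula
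\[
Y(\mu)_{(u,v),(u',v')}=\Pr\nolimits_\mu\big[\psi_x(u)=v\text{ and }\psi_x(u')=v'\big]
\]
defines a linear map. So $\{\mu:Y(\mu)\in\K\}$ is a linear relaxation for systems, in which the objective is the average probability that an equation is satisfied. Its size is at most $2^{n^c}+N^{O(t)}$, which is less than $2^{N^{c_0}}$ if $c$ is small and $n$ is large.

The objective never exceeds $1$, and every system has $\opt\ge1/2$. By the cited theorem, there are a system with $\opt\le1/2+\eta/2$ and a feasible $\mu$ with objective at least $1-\eta/2$. There are only $O(N^3)$ different equations. Rounding their multiplicities therefore gives a system $\Phi$ with $N^4$ equations and changes both values by $O(1/N)$. For large $n$, Lemma \ref{lem:red}(2) gives $\val(G_\Phi,H_\Phi)\le\epsilon$.

The images of the ends of an edge of $G_\Phi$ depend only on the at most $3t$ unknowns in its equations. Apply Lemma \ref{lem:red}(1) and a union bound within the distribution that $\mu$ gives these unknowns. Averaging over the edges shows that $Y(\mu)$ has objective at least $1-2t\eta$. Hence $\val_\K(G_\Phi,H_\Phi)\ge1-\epsilon$.
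\end{proof}

\subsection{Dense Graphs}

To prove Theorem \ref{thm:dense}, we group the $M$ variables of a sparse problem into blocks of size about $\sqrt M$, as in the birthday repetition of \cite{AIM}. Each block becomes a fiber. The next lemma, proved in the appendix, is used to hold the fibers in place.

\begin{lemma}\label{lem:rigid}
Let $T$ be a large integer and let $N=112T$. In time $2^{O(N\log N)}$ one can construct a graph $R$ on $[N]$, with no edges inside $[T]$, that has the following property. Let $\sigma,\tau$ be permutations of $[N]$, and let $s$ be the larger of the numbers of points that they move. Then at least $sN/56$ ordered pairs $(u,v)$ with $u\ne v$ satisfy
\[
\{u,v\}\not\subseteq[T],\qquad\{\sigma u,\tau v\}\not\subseteq[T],\qquad(A_R)_{uv}\ne(A_R)_{\sigma u,\tau v}.
\]
\end{lemma}

We also use a standard consequence of the sparsification lemma \cite{IPZ}, the quasilinear PCP theorem \cite{Din} and the reductions of \cite{PY}. There are constants $\gamma>0$ and $\Delta$ such that, under the Exponential Time Hypothesis, the maximum cut of an $M$-vertex graph of maximum degree at most $\Delta$ cannot be approximated within $\gamma M$ in time $2^{O(M^\beta)}$ for any $\beta<1$.

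\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $J$ be such a graph, and let $\kappa$ be the least number of edges that a cut of $J$ leaves uncut. Put $m=\lceil\sqrt M\rceil$ and $T=(2\Delta^2+2)m$.

First, we partition the vertices of $J$ into $T$ blocks of size at most $m$. We require that vertices within distance two lie in different blocks, and that at most one edge joins any two blocks. This can be done greedily, as in \cite{LM}. A new vertex must avoid at most $\Delta^2$ blocks containing a vertex within distance two, at most $\Delta^2m$ blocks already joined to the block of a neighbor, and at most $m$ full blocks.

Let $W=\F_2^m$. Within each block, associate distinct coordinates of $W$ with the vertices, and write $x_i$ for the coordinate of $x\in W$ associated with $i$. Take $N$ and $R$ from Lemma \ref{lem:rigid}. We define $G$ and $H$ on $[N]\times W$ as follows.
\begin{itemize}
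\item Fibers that are adjacent in $R$ are completely joined in both graphs.
\item If $\{i,j\}\in E_J$ joins the blocks $u,v\in[T]$, then $(u,x)$ and $(v,y)$ are adjacent in $G$ when $x_i=y_j$, and in $H$ when $x_i\ne y_j$.
\end{itemize}
We claim that $\dist(G,H)=\kappa|W|^2$.

Suppose first that $\psi$ preserves every fiber, and write $\psi(u,x)=(u,x+z_u(x))$. Mismatches occur only between fibers joined by an edge $\{i,j\}$ of $J$. There, the pair $(u,x),(v,y)$ is mismatched exactly when $z_u(x)_i=z_v(y)_j$. Choosing one uniform $x$ independently for each block $u$, the vectors $z_u(x)$ define a random cut of $J$. The number of mismatches is $|W|^2$ times the expected number of uncut edges. So it is at least $\kappa|W|^2$, and suitable constant maps $z_u$ attain this value.

Now suppose that $\psi$ moves $\theta|W|$ vertices out of their fibers. Let $\alpha_{uu'}$ be the fraction of the fiber over $u$ that is sent to the fiber over $u'$. This matrix is doubly stochastic, so by Birkhoff's theorem it is the expectation of a random permutation matrix. Let $\sigma,\tau$ be two independent copies of this permutation. Each moves $\theta$ points in expectation.

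For $u\ne v$, the number of ordered pairs of vertices over $(u,v)$ that are sent over $(u',v')$ is $|W|^2\Pr[\sigma u=u',\tau v=v']$. By Lemma \ref{lem:rigid}, $\psi$ therefore mismatches at least $\frac12|W|^2\theta N/56=\theta T|W|^2$ pairs that are not contained in $[T]\times W$. Redefine $\psi$ on the $\theta|W|$ displaced vertices so that it preserves every fiber. This removes all these mismatches, and it creates at most $\theta|W|\cdot T|W|$ new ones inside $[T]\times W$. The claim follows.

The graphs have $n=N2^m=2^{O(\sqrt M)}$ vertices, and $n^2=O(M)|W|^2$. So for small enough $\epsilon$, an approximation of $\dist(G,H)$ within $\epsilon n^2$ gives $\kappa$, and hence the maximum cut, within $\gamma M$. We may assume that $\delta<1$. An algorithm as in the theorem would then do this in total time $2^{O(M^{1-\delta/2})}$, a contradiction.
\end{proof}

\section{Appendix}

This appendix contains the two random graph constructions used above.

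\begin{proof}[Proof of Lemma \ref{lem:base}]
Include each pair in $[N]$ as an edge independently with probability $\rho=D/N\le q^{-8}$. Then delete all edges at vertices of degree greater than $2D$. Properties (F2) and (F3) survive the deletion of edges, so we verify them before the deletion.

(F1) By Chernoff's bound, there are at least $3ND/8$ edges before the deletion with probability at least $0.9$. Given that an edge is present, it is deleted with probability at most $2\exp(-D/3)$. By Markov's inequality, at most $ND/8$ edges are deleted with probability at least $0.9$.

(F2) A binomial variable with mean at most $\lambda$ is at least $j$ with probability at most $(\mathrm{e}\lambda/j)^j$. For $s\le4k$ we have $s/N\le q^{-12}$. Since $r/4\ge2$, the probability that (F2) fails is at most
\[
\sum_{s=1}^{4k}\left(\frac{\mathrm{e}N}{s}\right)^s\left(\frac{2\mathrm{e}q^5s}{N}\right)^{rs/4}
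\le\sum_{s=1}^{4k}\left(\frac{4\mathrm{e}^3q^{10}s}{N}\right)^s
\le\sum_{s\ge1}\left(\frac{81}{q^2}\right)^s<0.1.
\]

(F3) Fix $f$. Form an auxiliary graph whose nodes are the $2$-subsets of $[N]$, by joining $e$ to $f(e)$ whenever $f(e)$ is a $2$-subset different from $e$. It has at most $N^2/2$ edges. Its degrees are at most $17$, since a node has at most one image and at most $16$ preimages.

If (F3) fails for $f$, then the subgraph induced on $E_F$ has more than $ND/q^2$ non-isolated nodes. A maximal matching in it has at least $ND/(34q^2)$ edges. So it contains a matching of size $j=ND/(64q^2)=q^3rN/64$. The $2j$ nodes of a given matching lie in $E_F$ independently, so the probability of this event is at most
\[
\left(\frac{\mathrm{e}N^2}{2j}\right)^j\rho^{2j}=(32\mathrm{e}q^2\rho)^j\le\rho^{j/2}\le\rho^{5rN}.
\]
Since $D\le\rho^{-r}$, we have $N=D/\rho\le\rho^{-2r}$. The number of partial maps is thus at most $N^{2N}\le\rho^{-4rN}$. Hence (F3) fails with probability at most $\rho^{rN}<0.1$.

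All three properties therefore hold together with positive probability.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Include each pair not contained in $[T]$ as an edge independently with probability $1/2$. Fix $\sigma,\tau$ with $s\ge1$. By symmetry, we may assume that $\sigma$ moves $s$ points. Call $(u,v)$ a \emph{candidate} if $\sigma u\ne u$ and
\[
v\notin[T]\cup\tau^{-1}[T]\cup\{u,\ \sigma u,\ \tau^{-1}\sigma u\}.
\]
There are at least $s(N-2T-3)\ge sN/2$ candidates. Each involves two different $2$-subsets $\{u,v\}$ and $\{\sigma u,\tau v\}$, neither contained in $[T]$. A $2$-subset is involved in at most four candidates. So we can greedily choose $j\ge sN/14$ candidates, no two of which involve a common $2$-subset.

The chosen candidates satisfy $(A_R)_{uv}\ne(A_R)_{\sigma u,\tau v}$ independently with probability $1/2$. By Hoeffding's inequality, fewer than $j/4$ of them do so with probability at most $\exp(-j/8)$. At most $N^{4s}$ pairs $\sigma,\tau$ have a given value of $s$. The expected number of pairs for which this bad event occurs is therefore at most
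\[
\sum_{s\ge1}N^{4s}\exp(-sN/112)<1
\]
for large $N$. There are at most $(N!)^2$ bad events, and their probabilities, conditioned on any set of edge decisions, are binomial tails. So the method of conditional expectations finds $R$ in time $2^{O(N\log N)}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIM} S. Aaronson, R. Impagliazzo and D. Moshkovitz, \emph{AM with multiple Merlins}, Proc. CCC 2014.
\bibitem{AFK} S. Arora, A. Frieze and H. Kaplan, \emph{A new rounding procedure for the assignment problem with applications to dense graph arrangement problems}, Math. Program. 92 (2002).
\bibitem{AKKV} V. Arvind, J. K\"obler, S. Kuhnert and Y. Vasudev, \emph{Approximate graph isomorphism}, Proc. MFCS 2012.
\bibitem{AD} A. Atserias and A. Dawar, \emph{Definable inapproximability: new challenges for Duplicator}, J. Logic Comput. 29 (2019).
\bibitem{AF} A. Atserias and J. Fijalkow, \emph{Definable ellipsoid method, sums-of-squares proofs, and the graph isomorphism problem}, SIAM J. Comput. 52 (2023).
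\bibitem{AM} A. Atserias and E. Maneva, \emph{Sherali-Adams relaxations and indistinguishability in counting logics}, SIAM J. Comput. 42 (2013).
\bibitem{BW} E. Ben-Sasson and A. Wigderson, \emph{Short proofs are narrow: resolution made simple}, J. ACM 48 (2001).
\bibitem{CFI} J. Cai, M. F\"urer and N. Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12 (1992).
\bibitem{CSS} P. Codenotti, G. Schoenebeck and A. Snook, \emph{Graph isomorphism and the Lasserre hierarchy}, arXiv:1401.0758.
\bibitem{DGNN} A. Dahan, M. Grohe, D. Neuen and T. Novotn\'y, \emph{Robust graph isomorphism, quadratic assignment and VC dimension}, arXiv:2604.12584.
\bibitem{Din} I. Dinur, \emph{The PCP theorem by gap amplification}, J. ACM 54 (2007).
\bibitem{GW} O. Goldreich and A. Wigderson, \emph{Robustly self-ordered graphs: constructions and applications to property testing}, TheoretiCS 1 (2022).
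\bibitem{Gri} D. Grigoriev, \emph{Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity}, Theoret. Comput. Sci. 259 (2001).
\bibitem{GO} M. Grohe and M. Otto, \emph{Pebble games and linear equations}, J. Symb. Log. 80 (2015).
\bibitem{Has} J. H\aa stad, \emph{Some optimal inapproximability results}, J. ACM 48 (2001).
\bibitem{IPZ} R. Impagliazzo, R. Paturi and F. Zane, \emph{Which problems have strongly exponential complexity?}, J. Comput. System Sci. 63 (2001).
\bibitem{KMR} P. Kothari, R. Meka and P. Raghavendra, \emph{Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs}, Proc. STOC 2017.
\bibitem{Las} J. B. Lasserre, \emph{Global optimization with polynomials and the problem of moments}, SIAM J. Optim. 11 (2001).
\bibitem{LM} S.-M. Lee and J. Mitchem, \emph{An upper bound for the harmonious chromatic number of a graph}, J. Graph Theory 11 (1987).
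\bibitem{Lub} A. Lubotzky, \emph{Discrete Groups, Expanding Graphs and Invariant Measures}, Birkh\"auser, 1994.
\bibitem{Luks} E. M. Luks, \emph{Isomorphism of graphs of bounded valence can be tested in polynomial time}, J. Comput. System Sci. 25 (1982).
\bibitem{MMS} K. Makarychev, R. Manokaran and M. Sviridenko, \emph{Maximum quadratic assignment problem: reduction from maximum label cover and LP-based approximation algorithm}, ACM Trans. Algorithms 10 (2014).
\bibitem{Mal} P. N. Malkin, \emph{Sherali-Adams relaxations of graph isomorphism polytopes}, Discrete Optim. 12 (2014).
\bibitem{OWWZ} R. O'Donnell, J. Wright, C. Wu and Y. Zhou, \emph{Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs}, Proc. SODA 2014.
\bibitem{PY} C. H. Papadimitriou and M. Yannakakis, \emph{Optimization, approximation, and complexity classes}, J. Comput. System Sci. 43 (1991).
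\bibitem{Rao} A. Rao, \emph{Parallel repetition in projection games and a concentration bound}, SIAM J. Comput. 40 (2011).
\bibitem{RS} D. E. Roberson and T. Seppelt, \emph{Lasserre hierarchy for graph isomorphism and homomorphism indistinguishability}, TheoretiCS 3 (2024).
\bibitem{Sch} G. Schoenebeck, \emph{Linear level Lasserre lower bounds for certain $k$-CSPs}, Proc. FOCS 2008.
\bibitem{SA} H. D. Sherali and W. P. Adams, \emph{A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems}, SIAM J. Discrete Math. 3 (1990).
\bibitem{Tin} G. Tinhofer, \emph{Graph isomorphism and theorems of Birkhoff type}, Computing 36 (1986).
\bibitem{TF} J. Tucker-Foltz, \emph{Inapproximability of unique games in fixed-point logic with counting}, Proc. LICS 2021.
\end{thebibliography}

\end{document}
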